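# Rational maps are conjugate to the one-sided shift for all non-atomic invariant measures at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heicklen and Hoffman proved that a rational map of degree $d$, with its measure of maximal entropy, is isomorphic to the one-sided Bernoulli $d$-shift. We prove that a single Borel conjugacy between the Julia set and the one-sided $d$-shift works for all non-atomic invariant measures on both sides. For the measure of maximal entropy the conjugacy can be taken finitary, with a semialgebraic generating partition and exponential estimates.

## 1. Results

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and measure of maximal entropy $\mu$. Let $A=\{0,\dots,d-1\}$, let $\sigma$ be the shift on $\Sigma=A^{\mathbb N}$, and let $\beta$ be the uniform Bernoulli measure. Invariant measures are probability measures. Generators and isomorphisms are one-sided.

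### Previous results

Mañé [M2] proved that some iterate of $(f,\mu)$ is one-sided Bernoulli. Heicklen and Hoffman [HH] proved that $(J,f,\mu)\cong(\Sigma,\sigma,\beta)$, as conjectured in [FLM, Ly]. Briend [Br] proved the Bernoulli property for endomorphisms of $\mathbb P^k$.

To my knowledge, [HH] remains the strongest one-sided isomorphism theorem valid for all rational maps. It concerns one measure. Its proof uses the criterion of Hoffman and Rudolph [HR] and gives no regularity for the isomorphism. Explicit Bernoulli partitions are known in special cases, such as certain Lattès maps and expanding toral endomorphisms; see the discussions in [BK, Le].

Geometric coding trees [PUZ, Du] treat many measures at once, but in general give only factor maps. Hochman [Ho] obtained conjugacies valid for all non-atomic invariant measures for many *invertible* systems. Such results apply to natural extensions, which do not determine the one-sided isomorphism type.

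### New results

**Theorem 1.** *There are completely invariant Borel sets $X\subset J$ and $Y\subset\Sigma$, and a Borel bijection $\varphi:X\to Y$ with $\varphi\circ f=\sigma\circ\varphi$, such that:*

- *$X$ has full measure for every non-atomic $f$-invariant measure on $J$;*
- *$Y$ has full measure for every non-atomic $\sigma$-invariant measure on $\Sigma$.*

*Moreover, $\varphi$ agrees $\mu$-almost everywhere with the map $\iota$ of Theorem 2.*

Atomic measures must be excluded: $z^2$ has one fixed point in its Julia set, while the 2-shift has two.

**Theorem 2.** *The sphere has a partition into semialgebraic sets $P_0,\dots,P_{d-1}$, on each of which $f$ is injective, with the following properties.*

1. *The itinerary map $\iota:J\to\Sigma$ sends $\mu$ to $\beta$ and restricts to a homeomorphism between forward invariant sets of full measure.*
2. *For all but an exponentially small proportion of the words $w\in A^n$, the set $J\cap\bigcap_{i<n}f^{-i}P_{w_i}$ has diameter at most $d^{-n/8}$.*
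3. *The $t$-neighbourhood of $\bigcup_i\partial P_i$ has $\mu$-measure $O(t^\kappa)$ for some $\kappa>0$.*

Each theorem contains that of [HH], and the proofs use neither [HH] nor [HR]. Theorem 1 also needs a one-sided version of Krieger's generator theorem.

**Theorem 3.** *Let $T$ be an ergodic, at most $d$-to-one endomorphism of a non-atomic standard probability space. If $T$ has a finite generator and entropy less than $\log d$, then it has a generator with $d$ sets.*

Kowalski [Ko] obtained $d+1$ sets without the entropy hypothesis. That hypothesis is needed for $d$ sets, as the product of $(\Sigma,\sigma,\beta)$ with a two-cycle shows. Theorems 1 and 3 together describe all ergodic systems carried by a Julia set.

**Corollary.** *An ergodic endomorphism of a non-atomic standard probability space is isomorphic to $(J,f,\nu)$ for some invariant $\nu$ if and only if it is isomorphic to $(\Sigma,\sigma,\beta)$ or satisfies, modulo null sets, the hypotheses of Theorem 3.*

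Several tools are borrowed. Synchronizing words come from road colouring [AGW, AMT], the counting of inverse branches from [FLM, Ly], and coding trees from [PUZ]. Writing the measure into its own code and then applying Cantor–Bernstein follows [Ho].

### Notation and quoted facts

Distances, areas and derivatives refer to the round unit sphere. Let $\Lambda\ge2$ be a Lipschitz constant for $f$. Let $V$ be the set of critical values, so $\#V<2d$, and let $PC=\bigcup_{n\ge0}f^n(V)$, a countable set. We write $N_t(S)$ for the closed $t$-neighbourhood of $S$. A sequence is *exponentially small* if it is $O(\theta^n)$ for some $\theta<1$.

Besides textbook ergodic theory and descriptive set theory, we use the following facts.

- **(F1)** The preimages of any point of $J$ equidistribute to $\mu$. The measure $\mu$ has entropy $\log d$, and every other invariant measure has smaller entropy [FLM, Ly, M1].
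- **(F2)** The map $f$ has a fixed point that is repelling or has multiplier 1. It has infinitely many repelling cycles. If an open set $U$ meets $J$, then $f^n(U)\supset J$ for all large $n$ [Mi].
- **(F3)** An ergodic measure $\nu$ of positive entropy satisfies $\int\log|f'|\,d\nu>0$ (Ruelle's inequality [PU]).
- **(F4)** Let $\Omega$ be a two-sided mixing shift of finite type. Suppose an aperiodic Borel automorphism has ergodic measures whose entropies have supremum less than $h_{\rm top}(\Omega)$. Then it has a Borel equivariant embedding into $\Omega$, off a set that is null for all invariant measures [Ho, Theorem 1.5].

## 2. Proof of Theorem 2

We label the inverse branches of $f$ so that one word sends all of $J$ into a tiny disc.

Take a fixed point $p$ as in (F2), and let $\psi$ be the local inverse of $f$ fixing $p$. Then
$$\operatorname{dist}(\psi x,p)<\operatorname{dist}(x,p)\quad\text{for all }x\in J\setminus\{p\}\text{ near }p. \tag{1}$$
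This is clear if $p$ is repelling. Otherwise rotate $p$ to $0$ and write $f(z)=z+cz^{k+1}+\cdots$ with $c\ne0$. By the Leau–Fatou flower theorem, nonzero points of $J$ near $0$ satisfy $|\arg(cz^k)|<\pi/4$. Since $\psi(z)=z(1-cz^k+\cdots)$, (1) follows.

The backward orbit $O=\bigcup_n f^{-n}(p)$ is infinite. The set $O\cap PC$ is finite, because a critical orbit meeting $O$ is finite. Fix $q\in O\setminus(PC\cup\{p\})$ and put
$$\mu_n=d^{-n}\sum_{y\in f^{-n}(q)}\delta_y .$$
All iterated preimages of $q$ are simple and lie in $O\setminus PC$.

### 2.1. Choosing the cuts

There are $C,\kappa>0$ and $\theta<1$ such that, for all $x,t,n$,
$$\mu_n(B(x,t))\le C(t^\kappa+\theta^n),\qquad \mu(B(x,t))\le Ct^\kappa. \tag{2}$$
Indeed, no critical point in $J$ is periodic, so the local degrees of $f^k$ on $J$ are bounded independently of $k$. By compactness, there are $k$ and $t_0$ such that $f^k$ is at most $d^k/2$-to-one on every set $J\cap B(x,t_0)$. Hence
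$$\mu_n(B(x,t))\le\tfrac12\,\mu_{n-k}(B(f^kx,\Lambda^kt))\qquad(t\le t_0,\ n\ge k).$$
Iteration gives the first bound in (2), and (F1) then gives the second.

Call a closed set $S$ *thin* if $S\cap O\subset V$ and $(\mu_n+\mu)(N_{t_n}(S))$ is exponentially small whenever $t_n$ is. Finite unions of thin sets are thin.

**Lemma 4.** *Almost every circle with a given centre is thin and misses $V$. For $v\in V$ and almost every point $o$, the geodesic segment $[o,v]$ is thin.*

*Proof.* The conditions involving the countable sets $O$ and $V$ hold almost surely.

A given point is within $t$ of a circle of uniformly random radius with probability $O(t)$. A point at distance at least $\sqrt t$ from $v$ and from its antipode is within $t$ of $[o,v]$ with probability $O(\sqrt t)$. The mass of the remaining points is bounded by (2).

In both cases, the expectation of $(\mu_n+\mu)(N_{t_n}(S))$ is therefore exponentially small. Apply Markov's inequality and Borel–Cantelli to the countably many sequences $t_n=r^n$ with $r\in(0,1)$ rational. ∎

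**Lemma 5.** *There are a thin set $\Gamma\supset V$ and semialgebraic self-maps $g_0,\dots,g_{d-1}$ of the sphere such that:*

1. *$g_0(x),\dots,g_{d-1}(x)$ list $f^{-1}(x)$ with multiplicity;*
2. *each $g_i$ is continuous at every point outside $\Gamma$ and at every point of $V$;*
3. *$g_0(p)=p$, and $g_0^n\to p$ uniformly on $J$.*

*Proof.* All discs chosen below are open and round, with thin boundary missing $V$. Choose a disc $D$ centred at $p$ so small that (1) holds on $J\cap\overline D$. Then $\psi(J\cap\overline D)\subset J\cap D$, and by compactness $\psi^n\to p$ uniformly on $J\cap\overline D$. Choose $N$ with $J\subset f^N(D)$.

Put $K_N=J$. Suppose that a compact set $K_n\subset J\cap f^n(D)$ is given, with $n\ge1$. Cover it by finitely many discs $E$, each so small that some component $\widetilde E$ of $f^{-1}E$ has closure in $f^{n-1}(D)$. Call these the discs *of level $n$*. Let $K_{n-1}$ be the intersection of $J$ with the union of the closures of the $\widetilde E$. At the end $K_0\subset D$, and we declare $D$ to be the only disc of level 0.

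Choose $o$ so that the segments $[o,v]$, $v\in V$, are thin and form a star with the points of $V$ as leaves. Off this star, $f$ has $d$ holomorphic inverse branches. Let $\Gamma$ be the union of the star and the boundaries of all the discs.

On each of the finitely many components $F$ of the complement of $\Gamma$, number the branches $g_0,\dots,g_{d-1}$ subject to one rule. If $F$ lies in some disc, choose such a disc $E$ of least level. Require $g_0=\psi$ if that level is 0, and $g_0(F)\subset\widetilde E$ otherwise.

At $x\in\Gamma$, let $(g_0(x),\dots,g_{d-1}(x))$ be the lexicographically least of the finitely many limit values of this tuple from outside $\Gamma$. The resulting maps are semialgebraic and satisfy property 1. Near $v\in V$, the complement of $\Gamma$ is a disc slit along one radius. This set is connected, so each branch has a unique limit at $v$. This gives property 2.

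Let $x\in J$ lie in a disc of level $n$. Every component $F$ whose closure contains $x$ lies in that disc. So either $g_0(x)=\psi(x)\in D$, or $g_0(x)\in K_{n'-1}$ for some $1\le n'\le n$. Hence $g_0^N(J)\subset J\cap D$. Since $g_0=\psi$ on $D$, property 3 follows. ∎

For a word $w=w_0\dots w_{n-1}$, write $g_w=g_{w_0}\circ\dots\circ g_{w_{n-1}}$.

### 2.2. Safe words and a synchronizing word

Put $\lambda=d^{-1/4}$ and $B=B(q,R)$, with $R$ small. For a word $u$, let $U_u\subset W_u$ be the components of $f^{-|u|}B$ and $f^{-|u|}B(q,2R)$ containing $g_u(q)$. Call $u$ *safe* if every suffix $u'$ of $u$, including $u$ and the empty word, satisfies
$$W_{u'}\cap V=\emptyset,\qquad \operatorname{diam}U_{u'}\le\lambda^{|u'|},\qquad U_{u'}\cap\Gamma=\emptyset .$$
By induction on length, if $u$ is safe then $g_u$ maps $B$ conformally onto $U_u$.

Let $e_n$ be the proportion of words of length $n$ that are unsafe although all their proper suffixes are safe. For these words, the sets $W_u$ are disjoint and $f^n$ maps each of them univalently onto $B(q,2R)$. We count the three ways to fail.

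- Fewer than $2d$ of the $W_u$ meet $V$.
- We have $(\operatorname{diam}U_u)^2\le C\operatorname{area}W_u$ with $C$ absolute. Indeed, by the length–area inequality, some circle about $q$ of radius in $(R,2R)$ lifts to a curve of length $O(\sqrt{\operatorname{area}W_u})$. When the area is small, $U_u$ lies on the small side of that curve. So only $O(d^{n/2})$ of the $U_u$ have diameter greater than $\lambda^n$.
- For the remaining words, $g_u(q)\in N_{\lambda^n}(\Gamma)$.

Thus $e_n\le Cd^{-n/2}+\mu_n(N_{\lambda^n}(\Gamma))$. This bound is exponentially small and independent of $R$. For each fixed $n$ we have $e_n=0$ when $R$ is small, because $f^{-n}(q)$ misses $\Gamma$. Fix $R$ so that $\sum_n e_n\le\frac12$.

Put $B''=B(q,\eta R)$ and $B'=B(q,2\eta R)$, where $\eta$ is a small absolute constant. By Koebe's theorems, for safe $u$ some round disc lies between $g_u(B')$ and $g_u(B)$. Consequently,
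$$\text{the shortest geodesic between two points of }g_u(B')\text{ lies in }g_u(B). \tag{3}$$

Choose a word $u_0$ with $g_{u_0}(p)=q$. Since $\Gamma\cap O\subset V$, the map $g_{u_0}$ is continuous at $p$. By Lemma 5, the word $s=u_00\dots0$, with sufficiently many zeros, satisfies
$$g_s(J)\subset B''. \tag{4}$$
The word $s$ is nonconstant, because $q\neq p$.

**Lemma 6.** *Let $n\ge m$. The proportion of words of length $n$ that cannot be written as $usu'$, with $u$ safe and $|su'|<m$, is exponentially small in $m$, uniformly in $n$.*

*Proof.* Write independent uniform letters from right to left, in rounds. In each round, first write blocks of length $|s|$ until one equals $s$. Then continue until the word written to the left of that block becomes unsafe, at which point the round ends.

The duration $Z$ of a round satisfies $\mathbb P(Z<\infty)\le\frac12$, and $\mathbb P(n\le Z<\infty)$ is exponentially small. So $\mathbb E[e^{cZ};Z<\infty]<1$ for small $c>0$.

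Let $\tau$ be the time at which $s$ is completed in the round that never ends. Summing over the number of earlier rounds gives $\mathbb E e^{c\tau}<\infty$. The required decomposition exists whenever $\tau<m$. ∎

### 2.3. The isomorphism

Put $x\in P_i$ if $i$ is the least index with $g_i(fx)=x$. These sets are semialgebraic, $f$ is injective on each, and $\partial P_i\subset f^{-1}\Gamma$. Part 3 of Theorem 2 follows from the thinness of $\Gamma$ and the invariance of $\mu$.

The set in part 2 lies in $g_w(J)$. If $w=usu'$ with $u$ safe and $|u|\ge n/2$, then $g_w(J)\subset g_u(B)$, which has diameter at most $\lambda^{n/2}$. So Lemma 6 proves part 2.

By Borel–Cantelli, for $\beta$-almost every $a$ the closures of the nested sets $g_{a_0\dots a_{n-1}}(J)$ shrink to a point $\pi_0(a)$. The map $\pi_0$ is continuous on its domain and satisfies $f\pi_0=\pi_0\sigma$. Since $\pi_0(a)=\lim g_{a_0\dots a_{n-1}}(q)$, it sends $\beta$ to $\lim\mu_n=\mu$.

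As $\mu(\Gamma)=0$, almost every $a$ satisfies $\pi_0(\sigma^na)\notin\Gamma$ for all $n$. For such $a$, continuity of the $g_i$ off $\Gamma$ gives
$$\pi_0(\sigma^na)=g_{a_n}(\pi_0(\sigma^{n+1}a))\in\operatorname{int}P_{a_n}.$$
Thus $\iota(\pi_0a)=a$, and $\iota$ is continuous at $\pi_0(a)$. This proves part 1. ∎

## 3. An injective coding tree

Measures other than $\mu$ may concentrate near $\Gamma$. We therefore need a second coding, whose failures are described by very few words.

Let $\mathcal W$ be a set of words and $L$ a positive integer. A position $n$ is *clear* for $a\in\Sigma$ if no occurrence in $a$ of a word of $\mathcal W$ meets $[n-L,n+L]$. Let $\Sigma_{\mathcal W}$ be the set of sequences whose clear positions have lower density greater than $\frac12$. It is Borel and forward invariant.

**Proposition 7.** *There are $\mathcal W$ and $L$ such that:*

1. *$\#(\mathcal W\cap A^n)$ is bounded by a polynomial in $n$;*
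2. *$\sum_{w\in\mathcal W}(|w|+2L)\,d^{-|w|}<\frac12$;*
3. *there is an injective Borel map $\pi:\Sigma_{\mathcal W}\to\widehat{\mathbb C}$ with $f\pi=\pi\sigma$.*

*Proof.* Let $m$ be large, and put
$$\rho=e^{-m^2},\qquad K=m^3,\qquad L=2K.$$
We may assume $\lambda^K<\rho$ and $2\rho\Lambda^m<\eta R$. Constants $C$ do not depend on $m$. Write $a[i,j)=a_i\dots a_{j-1}$.

**Step 1: the initial paths.** For $w\in A^m$, choose $z_w$ uniformly at random in $B(g_w(q),\rho)$, independently. For $c\in A^{m+1}$, let $\gamma(c)$ be the shortest geodesic from $z_{c[0,m)}$ to $g_{c_0}(z_{c[1,m+1)})$. Its endpoints are independent unless $c$ is constant. For constant $c$, use instead two geodesics through an independent uniform point of the sphere.

All endpoints have densities at most $C\rho^{-2}$, since $f$ is Lipschitz. For a geodesic with independent uniform endpoints, the expected arclength measure is rotation invariant. So the expected arclength measure of $\gamma(c)$ is at most $C\rho^{-4}$ times area. Almost surely all the paths miss $PC$.

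The function $F_n(x)=\sum_{y\in f^{-n}x}|(f^n)'(y)|^{-2}$ has integral $4\pi$ over the sphere. By Cauchy–Schwarz, the squared lengths of the lifts of $\gamma(c)$ under $f^n$ have sum at most $2\pi\int_{\gamma(c)}F_n$. Sum over $c$, then over $n$ with weights $(n+1)^{-2}$, and take expectations. We can thus fix paths missing $PC$ such that, for all $n$,
$$\sum_{c\in A^{m+1}}\ \sum_{\text{lifts }\widetilde\gamma\text{ of }\gamma(c)\text{ under }f^n}\operatorname{length}(\widetilde\gamma)^2\le Cd^m\rho^{-4}(n+1)^2. \tag{5}$$

**Step 2: the coding map.** Put $z(a)=z_{a[0,m)}$ and $\gamma_0(a)=\gamma(a[0,m+1))$. Inductively, let $\gamma_n(a)$ be the lift of $\gamma_{n-1}(\sigma a)$ under $f$ that starts at the end of $\gamma_{n-1}(a)$. Let $\Pi(a)$ be the concatenation $\gamma_0(a)\gamma_1(a)\cdots$. After its first arc, $\Pi(a)$ is the lift of $\Pi(\sigma a)$ starting at $g_{a_0}(z(\sigma a))$.

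The arc $\gamma_n(a)$ depends only on $a[0,n+m+1)$. Its initial point depends only on $a[0,n+m)$, and we denote it by $\zeta(a[0,n+m))$. As $a[0,n)$ varies, $\gamma_n(a)$ runs once through the lifts of $\gamma_0(\sigma^na)$ under $f^n$.

Let $\pi(a)$ be the limit of the path $\Pi(a)$, when it exists. Since $f$ has finite fibres, $\pi(a)$ exists if and only if $\pi(\sigma a)$ does. In that case $f\pi(a)=\pi(\sigma a)$.

For $w\in A^{K+m}$, put $\Delta(w)=B(\zeta(w),\rho)$. For any word $u$, let $\Delta(u,w)$ be the component of $f^{-|u|}\Delta(w)$ containing $\zeta(uw)$.

**Step 3: the bad words.** Let $\mathcal W$ consist of three types of words.

- **(I)** Words of length $K+m$ that are not of the form $usu'$ with $u$ safe and $|su'|<m$.
- **(II)** Words of length $n+m+1$, with $n\ge K$, whose arc $\gamma_n$ is longer than $\rho/n^2$.
- **(III)** Words $uw$, with $|w|=K+m$ and $|u|>K$, such that $\Delta(u,w)$ meets $V$ but $\Delta(u',w)$ misses $V$ for every proper suffix $u'$ of $u$.

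By Lemma 6, type I words form a proportion of $A^{K+m}$ that is exponentially small in $m$. By (5), there are at most $Cd^m\rho^{-6}n^6$ type II words for each $n$. For fixed $w$ and $|u|$, the sets $\Delta(u,w)$ in type III are disjoint univalent pullbacks of a disc. So there are at most $2d\cdot d^{K+m}$ type III words of each length.

This proves property 1. The three contributions to the sum in property 2 are at most
$$Cm^3\theta^m,\qquad C\rho^{-6}\sum_{n\ge K}n^7d^{-n},\qquad C\sum_{n>K}nd^{-n},$$
for some $\theta<1$. All tend to zero as $m\to\infty$. Fix $m$ so that property 2 holds.

**Step 4: regular positions.** Fix $a\in\Sigma$. Call $j\ge K$ *regular* if $a[j-K,j+m)$ is not of type I. Then $s$ occurs inside this word at a position $k>j$ such that $a[j-K,k)$ is safe. Choose such a $k$, and for $j-K\le i\le k$ put
$$G_{i,j}=g_{a[i,k)},\qquad U_{i,j}=G_{i,j}(B).$$
The set $U_{i,j}$ misses $\Gamma$ and has diameter at most $\lambda^{k-i}$.

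The set $G_{i,j}(B')$ is a component of $f^{-(k-i)}B'$. Together with (4) and $2\rho\Lambda^m<\eta R$, this gives
$$N_{2\rho}\big(g_{a[i,j+m)}(J)\big)\subset G_{i,j}(B')\qquad(i=j,\ j+1). \tag{6}$$
Hence both endpoints of $\gamma_0(\sigma^ja)$ lie in $G_{j,j}(B')$. This path is a single geodesic, because $s$ is nonconstant. By (3), it lies in $U_{j,j}$.

More generally, if all positions in $[i,j]$ are regular and $j-i\le K$, then
$$\gamma_{j-i}(\sigma^ia)=g_{a[i,j)}\big(\gamma_0(\sigma^ja)\big)\subset U_{i,j}. \tag{7}$$
This follows by induction on $j-i$: the first $j-i$ arcs of $\Pi(\sigma^{i+1}a)$ miss $\Gamma$, so $g_{a_i}$ lifts them continuously.

Suppose now that all of $[i,i+K]$ is regular, and put $w=a[i,i+K+m)$. Both $\zeta(w)$ and $g_w(q)$ lie in $U_{i,i+K}$, which has diameter less than $\rho$. By (6),
$$\Delta(w)\subset U_{i,i}. \tag{8}$$
Suppose also that no type II word starts at $i$. Then the part of $\Pi(\sigma^ia)$ from $\gamma_K$ onward has length less than $\rho$. So it converges, and it lies with its limit in $\Delta(w)$. By (7) and (8), the whole path $\Pi(\sigma^ia)$ and its limit miss $\Gamma$.

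**Step 5: clear positions.** Let $n\ge2K$ be clear for $a$. The last conclusion of Step 4 applies to every $i\in[n-K,n+K+m]$. In particular, $\pi$ is defined on all of $\Sigma_{\mathcal W}$. Moreover,
$$\pi(\sigma^ia)=g_{a_i}\big(\pi(\sigma^{i+1}a)\big)\in P_{a_i}\qquad(n-K\le i<n+K+m). \tag{9}$$

For $0\le i\le n$, put $\Delta_i=\Delta\big(a[i,n),\,a[n,n+K+m)\big)$. By lifting, $\Delta_i$ contains the part of $\Pi(\sigma^ia)$ from $\gamma_{K+n-i}$ onward, together with its limit.

We claim that no $\Delta_i$ meets $V$. For $i\ge n-K$, (8) and (9) give $\Delta_i\subset U_{i,n}$, because $U_{i,n}$ is a component of $f^{-(n-i)}U_{n,n}$. So these $\Delta_i$ miss $V$. If some $\Delta_i$ with $i<n-K$ met $V$, the largest such $i$ would give a type III word covering position $n$. This proves the claim. In particular, every $\Delta_i$ is simply connected.

**Step 6: injectivity.** Let $a,b\in\Sigma_{\mathcal W}$ with $\pi(a)=\pi(b)$. They have arbitrarily large common clear positions $n$. By (9), they agree on $[n,n+K+m)$.

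Suppose that they agree on $[i+1,n+K+m)$, where $0\le i<n$. Then $\Pi(\sigma^{i+1}a)$ and $\Pi(\sigma^{i+1}b)$ have a common initial part, after which both stay in $\Delta_{i+1}$, limits included.

If $a_i\ne b_i$, the two lifts of this common part start at different points, so they end at different points. Since $\Delta_{i+1}$ is simply connected and misses $V$, the points $\pi(\sigma^ia)$ and $\pi(\sigma^ib)$ then lie in different components of $f^{-1}\Delta_{i+1}$. This is impossible, because these points are equal.

Hence $a_i=b_i$. By induction, $a$ and $b$ agree on $[0,n]$. As $n$ is arbitrarily large, $a=b$. ∎

## 4. The one-sided generator theorem

In this section, $T$ is an exactly $d$-to-one Borel map of a standard Borel space with $\sigma$-algebra $\mathcal F$. The measure $\nu$ is invariant, ergodic and non-atomic, with a finite generator $Q$ and entropy $h<\log d$. This setting covers Theorem 3, since missing preimages can be adjoined as a null set.

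A *labelling* is a Borel map $\alpha$ to $A$ that is bijective on each fibre of $T$. Labellings exist by the Lusin–Novikov theorem. Let $\iota_\alpha(x)=(\alpha(T^nx))_{n\ge0}$. Define a probability vector $\mathbf p^\alpha(y)$ by
$$\mathbf p^\alpha_i(Tx)=\nu(\alpha=i\mid T^{-1}\mathcal F)(x).$$
It lists the conditional probabilities of the preimages of $y$, in the order of their labels. Changing the labelling permutes its entries.

**Lemma 8.** *For every labelling $\alpha$, we have $\mathbf p^\alpha=\mathbf p'\circ\iota_\alpha$ almost everywhere, where the function $\mathbf p'$ depends only on the measure $(\iota_\alpha)_*\nu$.*

*Proof.* The partition $Q\vee\alpha$ generates, and $x$ is determined by $\alpha(x)$ and $Tx$. Hence
$$h=H(Q\vee\alpha\mid T^{-1}\mathcal F)=H(\alpha\mid T^{-1}\mathcal F)\le H\Big(\alpha\,\Big|\bigvee_{n\ge1}T^{-n}\alpha\Big)\le h.$$
Equality holds throughout. By strict concavity of entropy, the two conditional distributions of $\alpha$ coincide. ∎

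So wherever the conditional probabilities are unequal, their order can be read from the itinerary without error. We use this order to store information.

**Proposition 9.** *Given $N\ge1$, $\varepsilon>0$ and $t\in(0,1)$, there is a labelling $\alpha$ such that, with $\nu'=(\iota_\alpha)_*\nu$:*

1. *$\iota_\alpha$ is injective on a set of full measure;*
2. *$|\nu'[w]-d^{-|w|}|<\varepsilon$ for all words $w$ with $|w|\le N$;*
3. *$t$ is determined by $\nu'$ alone.*

*Suppose that $\nu$ ranges over a Borel set of measures, that $Q$ is taken from a countable list, and that $Q,N,\varepsilon,t$ are Borel functions of $\nu$. Then $\alpha$ can be taken jointly Borel in $\nu$ and $x$.*

Property 1 proves Theorem 3.

*Proof.* We discard null sets as needed, always keeping a forward invariant set.

**Step 1: a nearly uniform labelling.** Take any labelling and add $\omega(Tx)$ to it modulo $d$. Here $\omega$ takes independent uniform values on the atoms of a fine finite partition.

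As the partition is refined, the $\nu\times\nu$-probability that the $2N$ points $T^ix,T^ix'$, $1\le i\le N$, lie in distinct atoms tends to 1. For such pairs, the two new names of length $N$ are independent and uniform. So the measure of each word $w$ with $|w|\le N$ has mean tending to $d^{-|w|}$ and variance tending to 0. We obtain a labelling $\alpha_1$ satisfying property 2 with $\varepsilon/2$.

Let $\alpha_\downarrow$ and $\alpha_\uparrow$ label each fibre in decreasing and increasing order of conditional probability. In both, ties keep their $\alpha_1$-order. On each fibre, our labelling $\alpha$ will equal one of $\alpha_1,\alpha_\downarrow,\alpha_\uparrow$. In all three cases, sorting recovers $\alpha_\downarrow(x)$ from $\alpha(x)$ and $\mathbf p^\alpha(Tx)$.

Let $G$ be the set where $\mathbf p^{\alpha_1}$ is not the uniform vector. Since $h<\log d$, we have $\nu(G)>0$. For $y\in G$, define the *signal* $e(y)$ to be 1 if $\mathbf p^\alpha(y)$ is nondecreasing, and 0 otherwise. We can prescribe $e(y)=1$ or $0$ by using $\alpha_\uparrow$ or $\alpha_\downarrow$ on $T^{-1}y$.

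By Lemma 8, whatever we prescribe, $\iota_\alpha(x)$ determines the $\alpha_\downarrow$-itinerary of $x$, its visits to $G$, and the signals at those visits.

**Step 2: markers.** Put $b=3+\lceil\log_2\#Q\rceil$, and choose $k>b+3$ with $3N/k<\varepsilon/2$. Let $T_G$ be the first return map to $G$. Choose a set $M\subset G$ of positive measure whose $T_G$-return times are at least $k^2$. By Kac's formula, the points of any sufficiently small set with return time at least $k^2$ will do.

Visits to $M$ are called *markers*. In Step 3, each $x\in M$ will be assigned a *message* of $b$ bits. For $y\in G$, let $r\ge0$ be least with $T_G^ry\in M$. Prescribe
$$
e(y)=\begin{cases}
1,&1\le r\le k,\\
\text{bit }r-k-1\text{ of the message of }T_G^ry,&k+2\le r\le k+b+1,\\
0,&r\in\{0,\ k+1,\ k+b+2\},\\
0,&r>k+b+2\text{ and }k\mid r.
\end{cases}
$$
On all other fibres keep $\alpha_1$.

Among the $n\ge k^2$ visits to $G$ from one marker to the next, at most $2k+n/k$ have a prescribed signal. Thus $\nu(\alpha\ne\alpha_1)\le3/k$, which gives property 2.

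In the sequence of signals along an orbit, runs of ones have length at most $k$. The runs of length $k$ are exactly those with $r=k,\dots,1$. So $\iota_\alpha(x)$ determines all markers and their messages from some time on.

**Step 3: messages.** The partition $Q$ is measurable with respect to $\alpha_\downarrow\vee\bigvee_{i\ge1}T^{-i}Q$. So for any $\delta>0$ there are $\ell$ and a function $F$ such that
$$Q(x)=F\big(\alpha_\downarrow(x),Q(Tx),\dots,Q(T^\ell x)\big) \tag{10}$$
outside a set $E$ of measure less than $\delta$. Also choose a set $E'$, with $0<\nu(E')<\delta$, on which $(Q(Tx),\dots,Q(T^\ell x))$ is constant.

The markers cut an orbit into stretches, each running from one marker to just before the next. Call a time *active* if its stretch contains a visit to $E\cup E'$.

The density of active times is the integral of the $T$-return time to $M$ over those points of $M$ whose stretch is active. The return time is integrable, so this density tends to 0 with $\delta$. Fix $\delta$ so that it is less than $\nu(M)$.

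The *partner* of a marker time $i$ is the least $j\ge i$, if there is one, such that $[i,j]$ contains at least as many active times as markers.

Every sufficiently large active time $j$ is a partner. To see this, let $S(i,j)$ be the number of markers minus the number of active times in $[i,j]$. For a fixed marker $i_0$, we have $S(i_0,j)>0$ for all large $j$. Take the largest $i\in[i_0,j]$ with $S(i,j)\ge0$. Since $S(j,j)\le0$, this $i$ is a marker, $S(i,j)=0$, and
$$S(i,l)=-S(l+1,j)>0\qquad(i\le l<j).$$
So $j$ is the partner of a marker $i\ge i_0$.

Choose $M'\subset M$ with $\nu(M')=t\,\nu(M)$. The message of $x\in M$ records:

- whether $x\in M'$, as its first bit;
- whether the stretch starting at $x$ is active;
- the values of $Q$ and $1_{E'}$ at the partner time, or zeros if there is no partner.

All of this depends only on the forward orbit of $x$, so $\alpha$ is well defined.

**Step 4: decoding.** Suppose that $\iota_\alpha(x)=\iota_\alpha(y)$. Then $x$ and $y$ have the same $\alpha_\downarrow$-itinerary. From some time on they have the same markers and messages, hence the same active times and partners. So there is $j_0$ such that they have the same active times $j\ge j_0$, with the same values of $Q$ and $1_{E'}$ at those times.

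The orbit of $x$ visits $E'$ at arbitrarily large times $j$, and these times are active. At such a time $T^jy\in E'$ as well, so the two $Q$-itineraries agree on $[j+1,j+\ell]$.

This agreement propagates down to $j_0$. At active times it is already known, and at the other times it follows from (10). Since $Q$ generates, $T^{j_0}x=T^{j_0}y$. Since $\alpha$ is injective on fibres, $x=y$. This proves property 1.

By Lemma 8, $\nu'$ determines the law of the signal sequence. That law determines $k$, as the maximal length of a run of ones. It then determines $t$, as the frequency of a 1 two places before a run of length $k$. This proves property 3.

**Step 5: Borel dependence.** Conditional probabilities are jointly Borel in $(\nu,x)$, by martingale convergence along a fixed refining sequence of finite partitions.

The function $\omega$, the data $k,\delta,\ell,F$, and the small sets used to define $M$ and $E'$ can all be taken from countable lists. For the sets, use a countable generating algebra. Each requirement on these choices is a Borel condition on $\nu$, and we take the first choice that works.

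Finally, identify the space with a Borel subset of $[0,1]$ and put
$$M'=\{x\in M:\nu(M\cap[0,x])\le t\,\nu(M)\}.$$
This has the required measure because $\nu$ is non-atomic. ∎

## 5. Proof of Theorem 1

Let $\mathcal M$ be a Borel set of ergodic measures of one of the systems $(J,f)$ and $(\Sigma,\sigma)$. An *embedding* of $\mathcal M$ into the other system is a Borel map $(\nu,x)\mapsto\varphi_\nu(x)$ such that:

- each $\varphi_\nu$ is an isomorphism from $\nu$ to an invariant measure $\nu'$ of the other system;
- the map $\nu\mapsto\nu'$ is injective.

The inverses of a Borel family of isomorphisms also form a Borel family. This follows by disintegrating their graph measures over the second coordinate, measurably in the parameter.

We construct embeddings in both directions, first for entropy in $(0,\log d)$ and then for entropy zero. These classes of measures are Borel.

### 5.1. Positive entropy: from $J$ to $\Sigma$

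**Lemma 10.** *There is a countable list of finite partitions of $J$ that contains a generator for every ergodic measure of positive entropy.*

*Proof.* There is a finite Borel partition $\xi$ such that
$$|f'(x)|\operatorname{dist}(x,y)\le C\operatorname{dist}(fx,fy)$$
whenever $x,y$ lie in the same atom. Away from the critical points, use small atoms. Near a critical point, use narrow sectors in coordinates in which $f$ is $z\mapsto z^k$.

Taylor's formula gives $\operatorname{dist}(fx,fy)=|f'(x)|\operatorname{dist}(x,y)+O(\operatorname{dist}(x,y)^2)$. So for each $\varepsilon>0$ there is $c>0$ such that, for $x,y$ in the same atom with $f'(x)\neq0$,
$$\operatorname{dist}(fx,fy)\le c|f'(x)|^2\ \Longrightarrow\ \operatorname{dist}(x,y)\le \frac{e^\varepsilon}{|f'(x)|}\operatorname{dist}(fx,fy). \tag{11}$$

Let $\nu$ be ergodic with positive entropy. By (F3), $\chi=\int\log|f'|\,d\nu>0$. Take $\varepsilon=\chi/2$. By the ergodic theorem in the natural extension, for almost every backward orbit $(x_{-n})$ there is $r>0$ with
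$$\frac{re^{\varepsilon n}}{|(f^n)'(x_{-n})|}\le c\,|f'(x_{-n-1})|^2\qquad\text{for all }n\ge0.$$
Choose $r$, and a disc $D$ of diameter less than $r$ from a fixed countable base, so that these inequalities and $x_0\in D$ hold on a set of positive measure.

Almost every orbit visits this set at arbitrarily large times $n$. Suppose that $y$ has the same itinerary as such a point $x$ for the partition $\xi\vee\{D,D^c\}$. Applying (11) backwards from time $n$ gives
$$\operatorname{dist}(x,y)\le re^{\varepsilon n}/|(f^n)'(x)|,$$
which tends to 0. So this partition generates. ∎

That a given partition generates is a Borel condition on $\nu$. Indeed, it says that each set of a countable base can be approximated by finite unions of its cylinders.

Off the countable grand orbits of the critical points, $f$ is exactly $d$-to-one. Apply Proposition 9 with the first generator in the list, and with $t=t(\nu)$ a Borel injection into $(0,1)$. This embeds the ergodic measures on $J$ with entropy in $(0,\log d)$ into $\Sigma$.

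### 5.2. Positive entropy: from $\Sigma$ to $J$

Let $\nu$ be ergodic on $\Sigma$, with entropy $h\in(0,\log d)$. Take $\mathcal W,L,\pi$ from Proposition 7, and put
$$c=\tfrac12-\sum_{w\in\mathcal W}(|w|+2L)d^{-|w|}>0.$$
We choose $N$ and $\varepsilon$ in Proposition 9 so that $\nu'(\Sigma_{\mathcal W})=1$.

Let $j_n(x)$ be the conditional $\nu$-probability of $x$ given $\sigma^nx$. Then $j_n=\prod_{i<n}j_1\circ\sigma^i$ and $\int-\log j_1\,d\nu=h$. For any labelling $\alpha$ and any $w\in A^n$, each fibre of $\sigma^n$ contains exactly one point whose $\alpha$-itinerary begins with $w$. Therefore
$$\nu\{x:\iota_\alpha(x)\in[w],\ j_n(x)\le e^{-nh/2}\}\le e^{-nh/2}. \tag{12}$$

Pass to the natural extension, whose points are full orbits $(x_i)_{i\in\mathbb Z}$. Consider the event that $j_n(x_i)\le e^{-nh/2}$ for every interval $[i,i+n)$ that meets $[-L,L]$ and has length $n>N$. By the ergodic theorem in both time directions, its probability tends to 1 as $N\to\infty$. Choose $N$ so that this probability exceeds $1-c/3$ and
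$$\sum_{n>N}(n+2L)\,\#(\mathcal W\cap A^n)\,e^{-nh/2}<c/3.$$
This is possible because the word counts grow polynomially. The choice does not depend on $\alpha$.

Next choose $\varepsilon$ with $\varepsilon\sum_{w\in\mathcal W,\,|w|\le N}(|w|+2L)<c/3$. Both choices can be made Borel in $\nu$. Apply Proposition 9, again with $t(\nu)$ injective.

A word $w$ has $|w|+2L$ placements meeting $[-L,L]$. By (12), the probability that position 0 is not clear for the two-sided $\alpha$-itinerary is therefore less than
$$\frac c3+\frac c3+\sum_{w\in\mathcal W,\ |w|\le N}(|w|+2L)\,\nu'[w]<\frac12 .$$
The ergodic theorem now gives $\nu'(\Sigma_{\mathcal W})=1$.

The map $\pi$ is injective on $\Sigma_{\mathcal W}$ and does not depend on $\nu$. So the maps $\pi\circ\iota_\alpha$ are isomorphisms onto pairwise distinct ergodic $f$-invariant measures.

These measures have positive entropy, so they are carried by $J$. Indeed, the iterates of $f$ are equicontinuous on compact subsets of the Fatou set, so an ergodic measure on that set has zero entropy by the Brin–Katok formula. This gives the required embedding.

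### 5.3. Zero entropy

For coprime $n_1<n_2$, let $\Omega\subset\{0,1\}^{\mathbb Z}$ consist of the bi-infinite concatenations of the words $10^{n_1-1}$ and $10^{n_2-1}$. This is a mixing shift of finite type with positive entropy. It is contained in the natural extension of $\Sigma$.

**Lemma 11.** *For suitable $n_1,n_2$, the shift $\Omega$ also embeds in the natural extension of $(J,f)$.*

*Proof.* The set $PC$ contains only finitely many periodic points. So there is a repelling periodic point $x\notin PC$, say of period $k$. Choose a small linearizing neighbourhood $U$ of $x$, with inverse branch $\psi:U\to U$ of $f^k$, such that $f^l(\psi U)\cap U=\emptyset$ for $0<l<k$.

By (F2), there are $n\equiv1\pmod k$ and $y\in U\setminus\{x\}$ with $f^n(y)=x$. Let $\omega$ be the local inverse of $f^n$ sending $x$ to $y$. The point $y$ is not periodic. So some small closed disc $D\subset U$ about $y$ misses the finite set $\{f^iy:i\ge1\}$ and all the sets $\psi^j(D)$, $j\ge1$.

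For large $j$, the map $\omega\psi^j$ sends $D$ into its interior, and the points of its image have first return time $n+jk$ to $D$. Two consecutive values of $j$ give coprime return times $n_1,n_2$.

The two corresponding branches are strict contractions for the hyperbolic metric of $\operatorname{int}D$. Composing them assigns to each element of $\Omega$ a full orbit in $J$, continuously and equivariantly. This orbit lies in $D$ exactly at the positions of the ones, so the assignment is injective. ∎

In the natural extension of either system, consider the points that are generic for some non-atomic ergodic measure of zero entropy. They form an aperiodic Borel system whose invariant measures all have zero entropy. By (F4) it embeds, off a set null for all these measures, into $\Omega$. Hence it embeds into the natural extension of the other system.

An endomorphism of zero entropy is invertible almost everywhere, so the projection from its natural extension is an isomorphism. We thus obtain embeddings in both directions for the non-atomic ergodic measures of zero entropy.

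### 5.4. Assembling the conjugacy

Apply the Borel Cantor–Bernstein theorem to the injections between sets of measures found in §§5.1–5.3. By (F1), the only remaining non-atomic ergodic measures are $\mu$ and $\beta$, which we match by Theorem 2.

We obtain a Borel bijection $\Theta$ between the non-atomic ergodic measures on $J$ and those on $\Sigma$. It comes with a Borel family of isomorphisms
$$\varphi_\nu:(J,f,\nu)\to(\Sigma,\sigma,\Theta\nu),\qquad \varphi_\mu=\iota.$$

If $x$ is generic for such a measure $\nu$, put $\varphi(x)=\varphi_\nu(x)$. If $a$ is generic for $\Theta\nu$, put $\varphi^*(a)=\varphi_\nu^{-1}(a)$. These are Borel maps on Borel sets.

Let $X_0$ consist of the points outside the critical grand orbits along whose entire forward orbit the identities $\varphi^*\varphi=\mathrm{id}$ and $\varphi f=\sigma\varphi$ are defined and hold. Then $X_0$ is Borel and forward invariant, and it has full measure for every non-atomic ergodic $\nu$. The map $\varphi$ is injective on $X_0$. So $Y_0=\varphi(X_0)$ is Borel, and it has full measure for every $\Theta\nu$.

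Both systems have only countably many periodic points. Hence almost every ergodic component of a non-atomic invariant measure is non-atomic. So $X_0$ and $Y_0$ have full measure for all non-atomic invariant measures.

It remains to make the sets completely invariant. Restrict $\varphi$ to $X_0$, and put $X_n=f^{-n}X_0$ and $Y_n=\sigma^{-n}Y_0$. Suppose that $\varphi$ has been extended to a conjugacy $X_n\to Y_n$. For $x\in X_n$, it matches $f^{-1}(x)\cap X_n$ with $\sigma^{-1}(\varphi x)\cap Y_n$. Both fibres have exactly $d$ points, so we can match their remaining points using fixed Borel linear orders. This extends $\varphi$ to a Borel conjugacy $X_{n+1}\to Y_{n+1}$.

Taking $X=\bigcup_nX_n$ and $Y=\bigcup_nY_n$ proves Theorem 1. ∎
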